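\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\dd}{\,\mathrm d}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\tm}{\tau_{\max}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The supercritical Burgers' equation with stochastic transport]{The supercritical Burgers' equation with stochastic transport: a sharp threshold between shock formation and global regularity}
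\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Burgers' equation on $\T^d$, $d\ge2$, with dissipation of order $\gamma<1$ and smooth incompressible transport noise, and show that the effect of the noise reverses at $\gamma=2/3$. First, for $\gamma<2/3$, large data form shocks with high probability, uniformly over all isotropic noises, and high-frequency noise creates shocks almost instantly from every non-constant datum. Next, for $\gamma>2/3$, the same high-frequency noise gives global smooth solutions with high probability, for data of any size and at any positive intensity. The second result also holds for the supercritical surface quasi-geostrophic equation.
\end{abstract}

\maketitle

\section{Introduction}

We determine, apart from one borderline exponent, when smooth isotropic transport noise can prevent shocks in the fractional Burgers' equation
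\begin{equation}\label{burgers}
\dd u+u\,\partial_1u\dd t+\sum_k\xi_k\cdot\nabla u\circ\dd W^k_t=-\nu\Lambda^\gamma u\dd t .
\end{equation}
Here $x\in\T^d=\R^d/2\pi\mathbb Z^d$ with $d\ge2$, $\nu>0$, $\Lambda=(-\Delta)^{1/2}$ and $0<\gamma<1$. The $W^k$ are independent Brownian motions, the $\xi_k$ are smooth divergence-free vector fields, and $\circ$ denotes Stratonovich integration. Solutions stay bounded, and by a \emph{shock} we mean blow-up of the gradient.

Without noise the critical exponent is $\gamma=1$. One-dimensional solutions remain smooth for $\gamma\ge1$, whereas for every $\gamma<1$ some of them form shocks \cite{ADV07,KNS08}, and these are also solutions in dimension $d$. Alonso-Or\'an, Bethencourt de Le\'on and Takao \cite{ABT19} investigated, in one dimension, whether transport noise can remove shocks or create new ones. They treated the inviscid and the viscous equations, and asked whether the noise has a regularising effect in the supercritical range $\gamma<1$. We answer these questions for isotropic incompressible noise in all dimensions $d\ge2$; in dimension one, incompressible noise is only a random translation. We will show that:
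\begin{enumerate}
\item For $\gamma<2/3$, no isotropic noise prevents large data from forming shocks, whatever its intensity and spectrum.
\item For $\gamma<2/3$, high-frequency noise creates shocks even from data whose deterministic evolution is globally smooth.
\item For $\gamma>2/3$, the same noise prevents shocks for all time with high probability.
\end{enumerate}
If the dissipation is written as $(-\Delta)^\alpha$, the threshold is $\alpha=1/3$.

Regularisation by transport noise was proved for linear equations by Flandoli, Gubinelli and Priola \cite{FGP10}. For nonlinear equations, the main mechanism available with smooth noise is the scaling limit of Galeati \cite{Gal20}: noise of intensity $\kappa$, concentrated at frequencies $N\to\infty$, acts on large scales as an eddy viscosity $\kappa\Delta$. Flandoli and Luo \cite{FL21} used it to suppress blow-up in the vorticity form of the Navier--Stokes equations, and a general theory was developed in \cite{FGL21}. Recently, Agresti \cite{Agr26} treated the Navier--Stokes equations in velocity form, and Agresti, Butori and Luongo \cite{ABL26} treated Lie transport noise with logarithmic hyperdissipation. In these works the dissipation is at least as strong as the Laplacian. Inviscid equations have been reached by changing the noise, either to pseudo-transport noise \cite{JR26} or to spatially rough Kraichnan noise, which gives well-posedness in classes of weak solutions \cite{CM23,BGM24,GLP26}.

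In the present work the noise is a smooth transport and the dissipation is of lower order than the nonlinearity. To our knowledge, it was not known whether the eddy viscosity mechanism gives smooth solutions in this regime, or whether it can fail. The difficulty is that the noise drains the large scales by sending energy to small scales, where a supercritical nonlinearity is strongest.

The exponent $2/3$ has a heuristic explanation. Noise at frequency $N$ produces fluctuations of size $N^{-1}$ and strains them at rate $N^2$. As in Batchelor's theory \cite{Bat59}, they keep their size until they reach the frequency $K$ at which $K^\gamma\approx N^2$. There the nonlinearity steepens them at rate $K/N$, which is less than $N^2$ exactly when $\gamma>2/3$. The same exponent, which corresponds to Kolmogorov's scaling, appears in the non-uniqueness theory of the hypodissipative Navier--Stokes equations \cite{DeR19}.

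\subsection{Main results}
Initial data are deterministic, smooth and of mean zero. The fields $\xi_k$ are divergence-free and of mean zero, $\sum_k\|\xi_k\|_{C^m}^2<\infty$ for every $m$, and
\[
\sum_k\xi_k(x)\otimes\xi_k(y)=Q(x-y),\qquad Q(-z)=Q(z).
\]
We put $A(z)=Q(0)-Q(z)$ and call $\kappa=\tr Q(0)/(2d)$ the \emph{intensity}. The maximal existence time of the smooth solution is denoted by $\tm$.

\begin{definition}\label{def:iso}
Let $\Theta\ge1$. The noise is \emph{$\Theta$-isotropic} if there is a nondecreasing function $a:(0,\infty)\to(0,\infty)$, with $a(r)/r^2$ nonincreasing, such that
\[
a(|z|)I\le A(z)\le\Theta\,a(|z|)I,\qquad z\in[-\pi,\pi]^d\setminus\{0\}.
\]
\end{definition}

The basic example is the \emph{shell noise} of intensity $\kappa$ and frequency $N$,
\begin{equation}\label{shell}
Q(z)=\frac{2d\kappa}{(d-1)|S_N|}\sum_{j\in S_N}\Pi_j\cos(j\cdot z),\qquad S_N=\{j\in\mathbb Z^d:N\le|j|\le2N\},
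\end{equation}
where $\Pi_j$ is the orthogonal projection onto $j^\perp$. It has finitely many Fourier modes, and $Q(0)=2\kappa I$. For $N\ge N_0(d)$, which we always assume, it is $\Theta$-isotropic with $\Theta=\Theta(d)$; see Lemma \ref{lem:shell}. Adding the functions $a$ shows that every smooth sum of independent shell noises is isotropic with the same $\Theta$. This covers truncated Kraichnan-type spectra with any exponent, as well as lacunary spectra.

\begin{theorem}[Shock formation below the threshold]\label{thm:shock}
Let $0<\gamma<2/3$, $\nu>0$ and $\delta=(2-3\gamma)/10$.
\begin{enumerate}
\item Let $\partial_1u_0\not\equiv0$, $\Theta\ge1$ and $\varepsilon>0$. There are $T$ and $\lambda_0$ such that, for every $\lambda\ge\lambda_0$ and every $\Theta$-isotropic noise, the solution of \eqref{burgers} with datum $\lambda u_0$ satisfies
\[
\PP(\tm\le T/\lambda)\ge1-\varepsilon .
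\]
\item Let $u_0\not\equiv0$ and $\kappa,T>0$. The solution of \eqref{burgers} with datum $u_0$ and the shell noise \eqref{shell} satisfies
\[
\PP(\tm>T)\le CN^{-\delta},
\]
with $C$ independent of $N$. In particular, $\tm\to0$ in probability as $N\to\infty$.
\end{enumerate}
\end{theorem}

Part (2) includes data independent of $x_1$, for which the deterministic equation is linear. Both parts rest on the following improvement of the energy estimate.

\begin{theorem}[Gain of regularity, uniformly in the noise]\label{thm:gain}
Let $\gamma$ and $\delta$ be as in Theorem \ref{thm:shock}, and assume
\begin{equation}\label{normal}
\|u_0\|_\infty\le\tfrac12,\qquad\|\nabla u_0\|_\infty\le1,\qquad0<\nu\le1 .
\end{equation}
For every $\Theta$-isotropic noise and every $T>0$, the solution of \eqref{burgers} satisfies
\[
\nu\,\E\int_0^{T\wedge\tm}\|u\|_{H^{(\gamma+\delta)/2}}^2\dd t\le C(d,\gamma,\Theta,T).
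\]
\end{theorem}

Above the threshold we treat the more general equation
\begin{equation}\label{active}
\dd u+\cV u\cdot\nabla u\dd t+\sum_k\xi_k\cdot\nabla u\circ\dd W^k_t=-\nu\Lambda^\gamma u\dd t .
\end{equation}
Here either $\cV u=ue_1$, or $\cV$ is a Fourier multiplier, with symbol homogeneous of degree zero and smooth away from the origin, which maps real functions to real divergence-free fields. The choice $d=2$, $\cV=\nabla^\perp\Lambda^{-1}$ gives the surface quasi-geostrophic (SQG) equation. We compare $u$ with the solution of
\begin{equation}\label{limit}
\partial_t\bar u+\cV\bar u\cdot\nabla\bar u=\kappa\Delta\bar u-\nu\Lambda^\gamma\bar u,\qquad\bar u(0)=u_0 .
\end{equation}

\begin{theorem}[Global regularity above the threshold]\label{thm:global}
Let $2/3<\gamma<1$ and $\nu,\kappa,\varepsilon,q>0$. The solution of \eqref{active} with the shell noise \eqref{shell} satisfies
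\[
\PP\Big(\tm=\infty\ \text{ and }\ \sup_{t\ge0}\|u(t)-\bar u(t)\|_\infty\le N^{-1+\varepsilon}\Big)\ge1-CN^{-q}.
\]
The constant $C$ is independent of $N$ and depends on $u_0$ only through a bound on $\|u_0\|_{C^3}$.
\end{theorem}

\subsection{Structure of the paper}
Section \ref{sec:prelim} collects background results and an estimate for the large scales. In Section \ref{sec:shock} we derive a linear elliptic equation for the increments of $u$ and use it to prove Theorems \ref{thm:gain} and \ref{thm:shock}. Section \ref{sec:global} contains the proof of Theorem \ref{thm:global}. Section \ref{sec:outlook} lists the cases that remain open.

\section{Preliminaries and notation}\label{sec:prelim}

Lebesgue measure on $\T^d$ is normalised to have mass one, and $\|\cdot\|_p$ is the $L^p$ norm. We write $\delta_zf=f(\cdot+z)-f$ and $z=(z_1,z')\in\R\times\R^{d-1}$. The ball of radius $r$ about the origin of $\R^d$ is $B_r$. Constants $c,C>0$ may change from line to line.

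Recall that
\begin{equation}\label{kernel}
\Lambda^\gamma f=-c_{d,\gamma}\int_{\R^d}\frac{\delta_yf}{|y|^{d+\gamma}}\dd y .
\end{equation}
For even $p\ge2$ this gives
\begin{equation}\label{coercive}
\int f^{p-1}\Lambda^\gamma f\dd x=\frac{c_{d,\gamma}}2\iint\frac{\delta_yf\;\delta_y(f^{p-1})}{|y|^{d+\gamma}}\dd x\dd y\ge c_p\int\frac{\|\delta_yf\|_p^p}{|y|^{d+\gamma}}\dd y .
\end{equation}
If $f$ has mean zero, restricting $y$ to one period shows that the middle expression is also at least $c\|f\|_p^p$, with $c$ independent of $p$.

\subsection{Smooth solutions}
We use the standard local theory. Equation \eqref{active} has a unique maximal solution with paths in $C([0,\tm);C^\infty(\T^d))$, and
\begin{equation}\label{criterion}
\int_0^{\tm}\big(\|\nabla u\|_\infty+\|\nabla\cV u\|_\infty\big)\dd t=\infty\quad\text{a.s. on }\{\tm<\infty\}.
\end{equation}
This follows from the $H^m$ energy method of \cite{CFH19,ABT19,ART21}, in which the dissipative term has a favourable sign. The mean of $u$ is conserved, and the transport terms conserve $\|u\|_p$. Hence, for $t<\tm$,
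\begin{equation}\label{energy}
\|u(t)\|_2^2+2\nu\int_0^t\|\Lambda^{\gamma/2}u\|_2^2\dd s=\|u_0\|_2^2,\qquad\|u(t)\|_\infty\le e^{-c\nu t}\|u_0\|_\infty .
\end{equation}
The same $L^\infty$ bound holds for $\bar u$. Since \eqref{limit} is subcritical, parabolic regularity shows that $\bar u$ is global and smooth, with
\begin{equation}\label{ubar}
\|\bar u(t)\|_{C^2}+\|\cV\bar u(t)\|_{C^1}\le Ce^{-ct},
\end{equation}
where $C$ depends on $u_0$ through $\|u_0\|_{C^3}$.

If $u$ solves \eqref{burgers}, then $\lambda^{-1}u(t/\lambda)$ solves it with viscosity $\nu/\lambda$, fields $\lambda^{-1/2}\xi_k$ and rescaled Brownian motions. This scaling preserves $\Theta$-isotropy, so \eqref{normal} can always be arranged.

\subsection{Classical tools}
Let $G$ be a smooth symmetric matrix field with $\mu^{-1}I\le G\le\mu I$, and let $|b|\le\mu$. We use two Harnack inequalities \cite{GT,Mos64}, whose constants depend only on $\mu$ and on the sets involved.
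\begin{itemize}
\item If $V\ge0$ solves $\dv(G\nabla V)+b\cdot\nabla V=0$ in a connected open set, then $\sup V\le C\inf V$ on each compact subset.
\item If $U\ge0$ solves the backward equation $\partial_tU+\dv(G\nabla U)=0$ in $(1,5)\times B_{3m}$, where $G$ may depend on time, then $\sup_{B_{2m}}U(4,\cdot)\le C\inf_{B_{2m}}U(2,\cdot)$.
\end{itemize}
We also use two facts about functions $f\in W^{2,p}_{\rm loc}$ with $p>d$. It\^o's formula holds for $f$ in regions where the diffusion is nondegenerate \cite{Kry80}. At a local maximum of $f$, the essential lower limit of $G:\nabla^2f$ is nonpositive \cite{Bon67}.

\subsection{The shell noise}

\begin{lemma}\label{lem:shell}
For $N\ge N_0(d)$, the noise \eqref{shell} is $\Theta(d)$-isotropic, with $a(r)=c\kappa\min\{1,N^2r^2\}$.
\end{lemma}

\begin{proof}
The upper bound is immediate. Given a unit vector $e$, the set $S_N$ contains a lattice cube of side comparable to $N$ on which $|\Pi_je|^2\ge1/2$. The average of $e^{ij\cdot z}$ over this cube is a product of normalised Dirichlet kernels, so its modulus is at most $1-c\min\{1,N^2|z|^2\}$ on $[-\pi,\pi]^d$. Keeping only these $j$ in $e\cdot A(z)e$ gives the lower bound.
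\end{proof}

Fix a smooth radial function $0\le\chi\le1$, supported in $B_{1/4}$ and equal to one on $B_{1/8}$. Let $P_<$ be the Fourier multiplier with symbol $\chi(\cdot/N)$, and let $P_>=I-P_<$. Both are bounded on $L^p$, $1\le p\le\infty$, uniformly in $N$. For a stopping time $\tau$ we write
\[
\|f\|_{p,\tau}=\Big(\E\int_0^\tau\|f(t)\|_p^p\dd t\Big)^{1/p}.
\]
The next lemma holds for every $\gamma\in(0,1)$. Its proof uses the mild formulation, as in \cite{FGL24}.

\begin{lemma}\label{lem:large}
Let $u$ solve \eqref{active} with the noise \eqref{shell}, and put $v=u-\bar u$. For $2\le p<\infty$ and every stopping time $\tau\le\tm$,
\[
\|v\|_{p,\tau}\le C\|P_>u\|_{p,\tau}+CN^{-1},
\]
with $C$ independent of $N$ and $\tau$.
\end{lemma}

\begin{proof}
Let $\mathcal A=\kappa\Delta-\nu\Lambda^\gamma$. With $c_*=1/2$ for Burgers and $c_*=1$ otherwise, the It\^o equation for $v$ is
\[
\dd v=\mathcal Av\dd t-c_*\dv(u\cV v+v\cV\bar u)\dd t-\sum_k\dv(\xi_ku)\dd W^k .
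\]
By Fourier support, $P_<(\xi_kP_<u)=0$. Up to time $\tau$, the stochastic term in the mild equation for $P_<v$ is therefore
\[
Y(t)=-\sum_k\int_0^tP_<e^{(t-s)\mathcal A}\dv(\xi_kf(s))\dd W^k_s,\qquad f=\mathbf 1_{[0,\tau)}P_>u .
\]
Let $\Gamma_t$ be the kernel of $P_<e^{t\mathcal A}\nabla$. Parseval's identity gives
\[
\int_0^\infty\|\Gamma_t\|_2^2\dd t\le CN^d,\qquad\sum_k\langle\xi_k,F\rangle^2\le CN^{-d}\|F\|_2^2\quad\text{for all }F\in L^2(\T^d;\R^d).
\]
By the Burkholder--Davis--Gundy inequality, $\E|Y|^p\le C\,\E(N^{-d}|\Gamma|^2*f^2)^{p/2}$ pointwise, where $*$ is space-time convolution. Young's inequality yields $\|Y\|_{p,\infty}\le C\|P_>u\|_{p,\tau}$.

The operator $e^{t\mathcal A}\dv$ has norm at most $Ct^{-1/2}e^{-ct}$ on $L^p$. Using \eqref{energy} and \eqref{ubar}, we obtain for $t<\tau$
\[
\|v(t)\|_p\le\|P_>u(t)\|_p+\|Y(t)\|_p+CN^{-1}e^{-ct}+Ce^{-ct}\int_0^t\frac{\|v(s)\|_p}{\sqrt{t-s}}\dd s .
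\]
Choose $T_1$ so large that the last term defines an operator of norm at most $1/2$ from $L^p(0,\infty)$ to $L^p(T_1,\infty)$. On $(0,T_1)$ it has norm at most $1/2$ after introducing an exponential weight. It can thus be absorbed pathwise in $L^p(0,\tau)$, and taking expectations finishes the proof.
\end{proof}

\section{Shocks below the threshold}\label{sec:shock}

Entropy solutions of the deterministic one-dimensional Burgers' equation gain one third of a derivative \cite{LPT94,GP13,GJO15}. Here we prove an estimate of this kind which is uniform over isotropic noises. For $\gamma<2/3$, it will imply that $\nu\Lambda^\gamma$ removes very little energy at small scales. A smooth solution has no other way of losing energy, so a shock must form.

Throughout this section $u$ solves \eqref{burgers}, the noise is $\Theta$-isotropic and \eqref{normal} holds. In particular, $|\delta_zu|\le1$.

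\subsection{An equation for the increments}
Fix $T>0$ and $n\ge2$, and let $\tau=T\wedge\inf\{t:\|\nabla u(t)\|_\infty\ge n\}$. By \eqref{criterion}, $\tau<\tm$ and $\tau\uparrow T\wedge\tm$ as $n\to\infty$. No constant below depends on $n$. For $z\in\R^d$ and $w\ge0$, define
\begin{gather*}
h_t(z,w)=\int(\delta_zu(t)-w)_+\dd x,\qquad H(z,w)=\E\int_0^\tau h_t(z,w)\dd t,\\
\cD(z,w)=\E\,h_\tau(z,w)+\nu\,\E\int_0^\tau\!\!\int\mathbf 1_{\{\delta_zu>w\}}\Lambda^\gamma\delta_zu\dd x\dd t .
\end{gather*}
The function $H$ is nonincreasing in $w$, with $0\le H\le T$, and $0\le h_0\le\min\{1,|z|\}$. We set
\[
g(z)=H(z,0),\qquad\cL=A(z):\nabla_z^2=\dv_z(A\nabla_z\,\cdot\,),
\]
where we used $\dv A=0$. The following identity combines Kruzhkov's $L^1$ estimate \cite{Kru70}, Galilean invariance and Kraichnan's two-point equation \cite{Kra68}.

\begin{lemma}\label{lem:twopoint}
For each $w\ge0$, in the sense of distributions in $z$,
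\begin{equation}\label{twopoint}
(\cL-w\partial_{z_1})H=\cD-h_0 .
\end{equation}
Moreover, for every $z\neq0$,
\begin{equation}\label{Dbounds}
\cD\ge0,\qquad\int_0^\infty\cD(z,w)\dd w\le1,\qquad\cD(z,0)\ge c\nu|z|^{-\gamma}\big(2g(z)-g(2z)\big).
\end{equation}
\end{lemma}

\begin{proof}
Put $f=\delta_zu-w$ and apply It\^o's formula to $\int F(f)\dd x$ for smooth $F$. The noise transports $F(u(y)-u(x)-w)$ along the fields $(\xi_k(x),\xi_k(y))$, so its It\^o drift is given by the operator
\[
\tfrac12Q(0):(\nabla_x^2+\nabla_y^2)+Q(y-x):\nabla_x\nabla_y .
\]
After setting $y=x+z$ and integrating in $x$, this becomes $\cL$. With $b=\frac12(u(\cdot+z)-w+u)$, the nonlinearity contributes $-\partial_1(bf)-w\partial_{z_1}f$ to the equation for $f$. Its contribution to the drift of $\int F(f)$ is therefore
\[
-\int\big(fF'(f)-F(f)\big)\partial_1b\dd x-w\,\partial_{z_1}\int F(f)\dd x .
\]
Integrate up to $\tau$ and take expectations. Then let $F$ tend to the positive part, with $F'\to\mathbf 1_{(0,\infty)}$ boundedly. The first integral above vanishes in the limit, which proves \eqref{twopoint}.

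Next, put $J(y)=\int\mathbf 1_{\{f>0\}}(f-f(\cdot+y))\dd x$. Translation invariance of $\int f_+$ gives $J\ge0$, and by \eqref{kernel},
\[
\int\mathbf 1_{\{f>0\}}\Lambda^\gamma f\dd x=c_{d,\gamma}\int J(y)|y|^{-d-\gamma}\dd y\ge c|z|^{-d-\gamma}\int_{B_{|z|}}\big(J(y)+J(y+z)\big)\dd y .
\]
Thus $\cD\ge0$. If $w=0$, then $f(\cdot+y)+f(\cdot+y+z)=\delta_{2z}u(\cdot+y)$. Hence $J(y)+J(y+z)\ge2h_t(z,0)-h_t(2z,0)$, which gives the last inequality in \eqref{Dbounds}. Finally, $\langle\phi_+,\Lambda^\gamma\phi\rangle\le\langle\phi,\Lambda^\gamma\phi\rangle$ for every $\phi$, so \eqref{energy} yields
\[
\int_0^\infty\cD\dd w\le\frac12+\nu\,\E\int_0^\tau\|\Lambda^{\gamma/2}\delta_zu\|_2^2\dd t\le\frac12+2\|u_0\|_2^2\le1 .\qedhere
\]
\end{proof}

For fixed $n$, the function $H$ is Lipschitz and $\cD$ is bounded. Elliptic regularity gives $H(\cdot,w)\in W^{2,p}_{\rm loc}$ away from $2\pi\mathbb Z^d$, for all $p<\infty$. If $w>0$, then $H$, $\cD$ and $h_0$ vanish within distance $w/n$ of this lattice.

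The operator in \eqref{twopoint} generates the diffusion
\[
\dd Z_t=-we_1\dd t+\sum_k\big(\xi_k(Z_t)-\xi_k(0)\big)\circ\dd\widetilde W^k_t
\]
on $\R^d$, driven by auxiliary Brownian motions. We write $E_z$ for expectation when $Z_0=z$. The process $Z_t+wte_1$ is a martingale. The flow of $Z$ preserves volume, and its time reversal has the law of the flow with $w$ replaced by $-w$ \cite{Kun90}. For $w>0$ and integrable stopping times $\eta$, It\^o's formula gives
\begin{equation}\label{dynkin}
H(z,w)=E_zH(Z_\eta,w)+E_z\int_0^\eta(h_0-\cD)(Z_t,w)\dd t .
\end{equation}

\subsection{A Kolmogorov-type bound}
Fix an amplitude $0<\omega\le1$. For $\ell>0$, define
\begin{gather*}
\sigma(\ell)=\min\Big\{\ell,\sqrt{\ell a(\ell)/\omega}\Big\},\qquad\mathcal B_\ell=\{z:|z_1|\le\ell,\ |z'|\le\sigma(\ell)\},\\
M(\ell)=\int_\omega^{2\omega}\sup_{\mathcal B_\ell}H(\cdot,w)\dd w .
\end{gather*}
The length $\sigma(\ell)$ measures how far $Z$ spreads sideways while travelling a distance $\ell$. We have $B_{\sigma(\ell)}\subset\mathcal B_\ell\subset B_{2\ell}$, and the two monotonicity properties of $a$ give
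\begin{equation}\label{sigma}
L^{1/2}\sigma(\ell)\le\sigma(L\ell)\le L^{3/2}\sigma(\ell),\qquad L\ge1 .
\end{equation}

\begin{proposition}\label{prop:K41}
For all $\ell>0$, we have $M(\ell)\le C(1+T)\,\ell/\omega$, with $C=C(d,\Theta)$.
\end{proposition}

In particular, the expected space-time measure of $\{|\delta_{\ell e_1}u|>3\omega\}$ is $O(\ell/\omega^3)$. The proof uses one lemma for scales at which the noise dominates and one for scales at which the drift dominates. Their constants may depend on $d$ and $\Theta$.

\begin{lemma}\label{lem:noise}
Let $0<\rho\le\ell\le1/2$ and $a(\ell)\ge\theta\omega\ell$ for some $\theta>0$. Then
\[
\int_\omega^{2\omega}\sup_{B_{2\ell}}H\dd w\le C_\theta\int_\omega^{2\omega}\sup_{B_\rho}H\dd w+C_\theta\Big(\frac\ell\rho\Big)^d\frac\ell\omega .
\]
\end{lemma}

\begin{proof}
Fix $w\in[\omega,2\omega]$ and let $\eta$ be the exit time from $B_{4\ell}$. Optional stopping for the first coordinate gives $E_z\eta\le8\ell/\omega$, and the same bound holds for the reversed drift. By \eqref{dynkin}, the function $V(z)=E_zH(Z_\eta,w)$ satisfies
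\[
H(z,w)-\frac{8\ell}\omega\le V(z)\le H(z,w)+E_z\int_0^\eta\cD(Z_t,w)\dd t .
\]
It is a nonnegative solution of $(\cL-w\partial_1)V=0$ in the annulus $\ell<|z|<4\ell$, which is connected because $d\ge2$. After rescaling space by $\ell$ and normalising by $a(\ell)$, the diffusion matrix lies between $I$ and $16\Theta I$, and the drift is at most $2/\theta$. By Harnack's inequality, the values of $V$ on $\partial B_{2\ell}$ are comparable. The strong Markov property then gives $\sup_{B_{2\ell}}V\le C_\theta\inf_{B_{2\ell}}V$.

Volume preservation and time reversal show that
\[
\int_{B_\rho}E_z\int_0^\eta\cD(Z_t,w)\dd t\dd z\le\int_{B_{4\ell}}\cD(y,w)\,E^*_y\eta\dd y\le\frac{8\ell}\omega\int_{B_{4\ell}}\cD(y,w)\dd y,
\]
where $E^*$ refers to the reversed drift. Now bound $\inf_{B_{2\ell}}V$ by the average of $V$ over $B_\rho$, integrate in $w$, and use \eqref{Dbounds}.
\end{proof}

\begin{lemma}\label{lem:drift}
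Let $m$ be sufficiently large, depending on $d$ and $\Theta$. Suppose that $\ell\le1/2$, $a(\ell)<(6m)^{-2}\omega\ell$ and $0<\rho\le\sigma(\ell)$. Then
\[
M(\ell)\le C_m\int_\omega^{2\omega}\sup_{B_\rho}H\dd w+C_m\Big(\frac{\sigma(\ell)}\rho\Big)^d\frac\ell\omega+C\sum_{j\ge1}\frac{M(4^jm^2\ell)}{(2^jm)^4},
\]
where the last constant $C$ does not depend on $m$.
\end{lemma}

\begin{proof}
Write $\sigma=\sigma(\ell)$, so that $\sigma^2=\ell a(\ell)/\omega$ and $3m\sigma\le\ell/2$. Fix $w\in[\omega,2\omega]$ and put $t_0=\ell/w$. For $|z|\le2\ell$ and $t\le5t_0$, the quadratic variation of the martingale $Y_t=Z_t-z+wte_1$ grows at rate at most
\[
Ca(|Z_t|)\le Ca(\ell)\big(1+|Y_t|^2/\ell^2\big).
\]
Since $a(\ell)t_0\le\sigma^2\le\ell^2$, the Burkholder--Davis--Gundy and Gr\"onwall inequalities give
\begin{equation}\label{fourth}
E_z\sup_{t\le5t_0}|Y_t|^4\le C\sigma^4 .
\end{equation}

We first estimate $H$ near $\zeta=-4\ell e_1$. Let $\eta$ be the exit time of $(t,Z_t)$ from the tube
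\[
\{(t,y):t<5t_0,\ |y+wte_1|<3m\sigma\}.
\]
Let $U(t,y)$ be the expectation of $H(Z_\eta,w)$ for the process started from $y$ at time $t$. In the part of the tube where $t>t_0$, we have $\ell/2\le|y|\le6\ell<\pi$. There, in the variables $t/t_0$ and $(y+wte_1)/\sigma$, the function $U$ solves a backward parabolic equation without drift, whose diffusion matrix lies between $I/8$ and $36\Theta I$.

For large $m$, \eqref{fourth} shows that a process started in $B_\rho$ at time zero satisfies $|Z_t+wte_1|<2m\sigma$ on $[0,2t_0]$ with probability at least $1/2$. The parabolic Harnack inequality and the Markov property therefore give
\[
\sup_{\zeta+B_{2m\sigma}}U(4t_0,\cdot)\le C_m\inf_{-2\ell e_1+B_{2m\sigma}}U(2t_0,\cdot)\le2C_m\inf_{B_\rho}U(0,\cdot).
\]
By \eqref{dynkin}, $H\le U(4t_0,\cdot)+t_0$ on $\zeta+B_{2m\sigma}$, and $U(0,z)\le H(z,w)+E_z\int_0^\eta\cD$.

The tube projects into $\mathcal C=\{|y_1|\le6\ell,\ |y'|\le3m\sigma\}$, which does not depend on $w$, and it covers each point for a time at most $6m\sigma/\omega$. Volume preservation gives
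\[
\int_{B_\rho}E_z\int_0^\eta\cD(Z_t,w)\dd t\dd z\le\frac{6m\sigma}\omega\int_{\mathcal C}\cD(y,w)\dd y .
\]
Averaging over $B_\rho$, integrating in $w$ and using \eqref{Dbounds}, we obtain
\begin{equation}\label{upstream}
\int_\omega^{2\omega}\sup_{\zeta+B_{2m\sigma}}H\dd w\le C_m\int_\omega^{2\omega}\sup_{B_\rho}H\dd w+C_m\Big(\frac\sigma\rho\Big)^d\frac\ell\omega .
\end{equation}

Now take any $z\in\mathcal B_\ell$, and put $t=(z_1+4\ell)/w\le5t_0$. By \eqref{dynkin},
\[
H(z,w)\le E_zH(Z_t,w)+5t_0,\qquad\text{where }Z_t-\zeta=(0,z')+Y_t .
\]
For $j\ge1$, the event $2^{j-1}m\sigma<|Z_t-\zeta|\le2^jm\sigma$ has probability at most $C(2^jm)^{-4}$, by \eqref{fourth}. On this event $Z_t\in\mathcal B_{4^jm^2\ell}$, by \eqref{sigma}. If none of these events occurs, then $Z_t\in\zeta+B_{2m\sigma}$. We conclude by taking the supremum over $z$, integrating in $w$ and applying \eqref{upstream}.
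\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:K41}]
Let $\Sigma=\sup_{\ell>0}\omega M(\ell)/\ell$. This is finite, because $M$ is bounded and vanishes for $2\ell<\omega/n$. For $\ell\ge1/2$, the ratio is at most $2T$.

For $\ell\le1/2$, take $L\ge1$ and $\rho=\sigma(\ell/L)\ge L^{-3/2}\sigma(\ell)$, so that $B_\rho\subset\mathcal B_{\ell/L}$. Apply either Lemma \ref{lem:drift} or Lemma \ref{lem:noise} with $\theta=(6m)^{-2}$; in the latter case $\sigma(\ell)\ge\ell/(6m)$. Altogether,
\[
\Sigma\le\Big(\frac{C_m}L+\frac C{m^2}\Big)\Sigma+C_{m,L}+2T .
\]
Choose $m$, and then $L$, so that the factor in brackets is at most $1/2$.
\end{proof}

\subsection{Gain of regularity}
If the noise is weak at some scales, Proposition \ref{prop:K41} says little about increments transversal to $e_1$. At those scales we use the dissipation instead. The argument is an $L^1$ version of the modulus of continuity method of \cite{KNS08}.

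\begin{lemma}\label{lem:visc}
There is $c_0=c_0(d,\gamma,\Theta)>0$ with the following property. Suppose that $r_1>0$, $0<R\le1$ and
\[
a(\rho)\le c_0\nu\rho^{-\gamma}(\rho^2+r_1^2)\qquad\text{for all }0<\rho\le R .
\]
Then, for $|z|\le\min\{r_1,R\}$,
\[
g(z)\le Cr_1^{2/3}\Big(R^{-2/3}\sup_{B_{2R}}g+\nu^{-1}\Big).
\]
\end{lemma}

\begin{proof}
Let $\Phi(z)=(|z|^2+r_1^2)^{1/3}$, and let $g/\Phi$ attain its maximum $\mu$ over $\overline{B_{2R}}$ at $y$. We may assume $\mu>0$, so that $y\ne0$. If $|y|\ge R$, then $\mu\le R^{-2/3}\sup_{B_{2R}}g$.

If $|y|<R$, then $2g(y)-g(2y)\ge(2-2^{2/3})\mu\Phi(y)$. Lemma \ref{lem:twopoint} and the maximum principle for $g-\mu\Phi$ at $y$ give
\[
c\nu|y|^{-\gamma}\mu\Phi(y)-|y|\le\mu\cL\Phi(y)\le\frac{Ca(|y|)}{|y|^2+r_1^2}\,\mu\Phi(y)\le Cc_0\nu|y|^{-\gamma}\mu\Phi(y).
\]
For small $c_0$, this implies $\mu\le C/\nu$. In both cases the claim follows from $g\le\mu\Phi$.
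\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gain}]
Constants may now depend on $T$. Let $t_r=r^\gamma/\nu$ be the dissipation time at scale $r$, and put $X(z)=\E\int_0^\tau\|\delta_zu\|_2^2\dd t$. The energy identity and the Cauchy--Schwarz inequality give
\begin{equation}\label{apriori}
X(z)\le Ct_{|z|},\qquad g(z)\le Ct_{|z|}^{1/2}.
\end{equation}
Let $r=|z|$ be small, and define $\lambda$ by $\lambda^4=r^{3\gamma/2-1}$. Since $\gamma<2/3$, we have $\lambda\to\infty$ as $r\to0$. We claim that
\begin{equation}\label{claim}
\omega H(z,2\omega)\le Ct_r/\lambda\qquad\text{for all }0<\omega\le1 .
\end{equation}
Set $\ell=\omega t_r/\lambda$ and $\mu=\ell/r$. As $\nu\le1$, we have $r\le\lambda^{-4}t_r^{3/2}$, and hence
\begin{equation}\label{omega}
\omega=\mu\lambda r/t_r\le\mu\lambda^{-3}t_r^{1/2}.
\end{equation}

\emph{Case 1: $\sigma(\ell)\ge r$.} Then $z\in\mathcal B_\ell$, and Proposition \ref{prop:K41} gives $\omega H(z,2\omega)\le M(\ell)\le Ct_r/\lambda$.

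\emph{Case 2: $\mu\le\lambda$.} By \eqref{apriori} and \eqref{omega}, $\omega H(z,2\omega)\le\omega g(z)\le C\lambda^{-2}t_r$.

\emph{Case 3: $\sigma(\ell)<r$ and $\mu>\lambda$.} Since $\ell>r$, we must have $a(\ell)<r^2\omega/\ell=\lambda\nu r^{2-\gamma}$. Put
\[
r_1=\lambda r,\qquad R=\min\{1,\,r(\mu/\lambda)^{2/\gamma}\}\ge r .
\]
For $\rho\le R$, the inequality $a(\rho)\le a(\ell)(1+\rho^2/\ell^2)$ gives
\[
a(\rho)\le\lambda^{\gamma-1}\nu r_1^{2-\gamma}+\lambda^{-1}\nu\rho^{2-\gamma}\le2\lambda^{\gamma-1}\nu\rho^{-\gamma}(\rho^2+r_1^2).
\]
Thus Lemma \ref{lem:visc} applies when $r$ is small, and by \eqref{apriori},
\[
g(z)\le C(\lambda r)^{2/3}\big(R^{-2/3}t_R^{1/2}+\nu^{-1}\big).
\]
If $R=1$, the first term in the bracket is at most the second. If $R<1$, then $t_R^{1/2}=t_r^{1/2}\mu/\lambda$ and $(r/R)^{2/3}\le(r/R)^\gamma=(\lambda/\mu)^2$. Also, $(\lambda r)^{2/3}\nu^{-1}=\lambda^{-2}t_r$. Therefore
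\[
g(z)\le C\lambda^2\mu^{-1}t_r^{1/2}+C\lambda^{-2}t_r .
\]
Multiply by $\omega$, using \eqref{omega} for the first term and $\omega\le1$ for the second. This completes the proof of \eqref{claim}.

Now $X(z)=2\int_0^1(H(z,w)+H(-z,w))\dd w$. We use $H\le T$ for $w\le4r$ and sum \eqref{claim} over dyadic $\omega\in[r,1]$. This gives
\[
\nu X(z)\le Cr^{\gamma+(2-3\gamma)/8}\log(2/r).
\]
By \eqref{apriori}, the bound extends to all $r\le1$. For functions of mean zero,
\[
\|u\|_{H^{(\gamma+\delta)/2}}^2\le C\int_{B_1}\frac{\|\delta_zu\|_2^2}{|z|^{d+\gamma+\delta}}\dd z .
\]
Since $\delta<(2-3\gamma)/8$, the theorem follows by integrating in $z$ and letting $n\to\infty$.
\end{proof}

\subsection{Results on shock formation}

\begin{proof}[Proof of Theorem \ref{thm:shock}(1)]
By scaling, we may fix $u_0$ as in \eqref{normal} and must find $T$ such that $\PP(\tm>T)\le\varepsilon$ for all small $\nu$ and all $\Theta$-isotropic noises. Let
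\[
\mathcal E_T=2\nu\int_0^{T\wedge\tm}\|\Lambda^{\gamma/2}u\|_2^2\dd t .
\]
Interpolating Theorem \ref{thm:gain} with the $L^2$ bound gives, uniformly in the noise,
\begin{equation}\label{smalldiss}
\E\,\mathcal E_T\le C_T\,\nu^{\delta/(\gamma+\delta)} .
\end{equation}

\emph{Noise of small intensity.} We compare with free transport in the kinetic formulation of \cite{LPT94}. Choose $x_0$ and $T_1$ with $1+T_1\partial_1u_0(x_0)<0$, and put $\zeta_0=u_0(x_0)$. The function $F(x,\zeta)=u_0(x-\zeta T_1e_1)-\zeta$ vanishes at $(x_0+\zeta_0T_1e_1,\zeta_0)$, and $\partial_\zeta F>0$ there. A smooth bump $\psi\ge0$ concentrated near this point therefore satisfies $\iint\mathbf 1_{\{F>0\}}\partial_\zeta\psi\dd x\dd\zeta<0$. Define
\[
\Psi(t,x,y)=\int_{-\infty}^y(\partial_\zeta\psi)\big(x+(T_1-t)\zeta e_1,\zeta\big)\dd\zeta,\qquad I(t)=\int\Psi(t,x,u(t,x))\dd x .
\]
Then $I(0)<0$, whereas $I(T_1)=\int\psi(x,u(T_1,x))\dd x\ge0$ on $\{\tm>T_1\}$.

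In It\^o's formula for $I$, the terms coming from $\partial_t\Psi$ and $u\partial_1u$ add up to a total $x_1$-derivative. Integrating the noise terms by parts, we obtain
\[
\dd I=\int\Big(\tfrac12Q(0):\nabla_x^2\Psi-\nu\,\partial_y\Psi\,\Lambda^\gamma u\Big)\dd x\dd t+\sum_k\int\xi_k\cdot\nabla_x\Psi\dd x\dd W^k,
\]
with the partial derivatives of $\Psi$ evaluated at $y=u(t,x)$. Since $\partial_y\Psi$ is Lipschitz, the drift is bounded by $C\kappa+C\nu(1+\|\Lambda^{\gamma/2}u\|_2^2)$. The quadratic variation grows at rate at most $C\kappa$. Markov's inequality gives
\[
\PP(\tm>T_1)\le C\big(\kappa+\sqrt\kappa+\nu+\E\,\mathcal E_{T_1}\big).
\]
By \eqref{smalldiss}, there is $\kappa_0>0$ such that this is at most $\varepsilon$ for all $\kappa\le\kappa_0$ and all small $\nu$.

\emph{Noise of intensity $\kappa\ge\kappa_0$.} Since $Q(0)=\int_{\T^d}A$, we have $a(1/2)\ge c\kappa_0$. Hence Lemma \ref{lem:noise} applies at scale $1/2$ with $\theta=\theta(\kappa_0)$. Take $\rho=\sigma(\ell)$ with $\ell\le1/2$; by \eqref{sigma}, this is bounded below in terms of $\ell$ and $\kappa_0$. Together with Proposition \ref{prop:K41}, we obtain
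\[
\omega\sup_{B_1}H(\cdot,2\omega)\le C_{\kappa_0}(1+T)\,\ell/\omega+C_{\kappa_0,\ell,\omega}.
\]
Moreover, $\|u\|_2^2\le C\int_{B_1}\|\delta_zu\|_2^2\dd z$ and
\[
\|\delta_zu\|_2^2\le\|\delta_zu\|_1=2h_t(z,0)\le4\omega+2h_t(z,2\omega).
\]
Letting $n\to\infty$, we find for $T\ge1$
\[
\frac1T\,\E\int_0^{T\wedge\tm}\|u\|_2^2\dd t\le C\omega+\frac{C_{\kappa_0}\ell}{\omega^2}+\frac{C_{\kappa_0,\ell,\omega}}T .
\]
Choose $\omega$, then $\ell$, then $T\ge T_1$, so that the right-hand side is at most $\varepsilon\|u_0\|_2^2/4$. On the event $\{\tm>T,\ \mathcal E_T\le\|u_0\|_2^2/2\}$, the energy identity gives $\|u\|_2^2\ge\|u_0\|_2^2/2$ throughout $[0,T]$. This event therefore has probability at most $\varepsilon/2$. By \eqref{smalldiss}, $\PP(\mathcal E_T>\|u_0\|_2^2/2)\le\varepsilon/2$ for small $\nu$, which finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shock}(2)]
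Rescale so that \eqref{normal} holds. Let $v=u-\bar u$ and $\tau'=T\wedge\tm$. Lemma \ref{lem:shell} and Theorem \ref{thm:gain} give $\|P_>u\|_{2,\tau'}\le CN^{-(\gamma+\delta)/2}$. By Lemma \ref{lem:large}, the same bound holds for $\|v\|_{2,\tau'}$. Interpolating again with Theorem \ref{thm:gain},
\begin{equation}\label{strongconv}
\E\int_0^{\tau'}\|v\|_{H^{\gamma/2}}^2\dd t\le CN^{-\delta}.
\end{equation}
Consider the norm
\[
\|f\|_*^2=\int_0^T\Big(\|f(t)\|_2^2+2\nu\int_0^t\|\Lambda^{\gamma/2}f(s)\|_2^2\dd s\Big)\dd t .
\]
On $\{\tm>T\}$ we have $\|u\|_*^2=T\|u_0\|_2^2$, by \eqref{energy}. On the other hand,
\[
\|\bar u\|_*^2=T\|u_0\|_2^2-2\kappa\int_0^T\!\!\int_0^t\|\nabla\bar u\|_2^2\dd s\dd t<T\|u_0\|_2^2 .
\]
Thus $\|v\|_*\ge c>0$ on this event, with $c$ independent of $N$. The result follows from \eqref{strongconv} and Markov's inequality.
\end{proof}

\section{Global well-posedness above the threshold}\label{sec:global}

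We now prove Theorem \ref{thm:global}. Let $\epsilon>0$ be small and let $p>d$ be a large even integer, such that
\begin{equation}\label{param}
5\epsilon<3-\frac2\gamma,\qquad3\epsilon<\varepsilon,\qquad\frac{2d}{\gamma p}\le\epsilon,\qquad\epsilon p\ge q+2 .
\end{equation}
The first condition can be met precisely because $\gamma>2/3$. Put
\[
K=N^{2/\gamma},\qquad T_0=N^{-2+2\epsilon},\qquad\tau=\inf\{t<\tm:\|\nabla u\|_\infty+\|\nabla\cV u\|_\infty\ge T_0^{-1}\},
\]
with $\inf\emptyset=\infty$. By \eqref{criterion}, either $\tau<\tm$ or both times are infinite. Let $v=u-\bar u$ and $b=\mathbf 1_{[0,\tau)}\cV u$. Constants are independent of $N$, which we may assume to be large.

Denote by $\mathcal S_{s,t}$ the solution operator of the linear equation
\begin{equation}\label{linear}
\dd\phi+b\cdot\nabla\phi\dd t+\sum_k\xi_k\cdot\nabla\phi\circ\dd W^k=-\nu\Lambda^\gamma\phi\dd t .
\end{equation}
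It is a contraction on $L^\infty$. Since $\|\nabla b\|_\infty\le T_0^{-1}$, its solutions satisfy, pathwise,
\begin{equation}\label{linenergy}
\sup_{s\le t\le s+T_0}\|\phi(t)\|_2^2+\int_s^{s+T_0}\|\Lambda^{\gamma/2}\phi\|_2^2\dd t\le C\|\phi(s)\|_2^2 .
\end{equation}
The proof has four steps.

\medskip
\noindent\textsl{Step 1: The noise removes high frequencies.} The method of testing against a Fourier weight is familiar from the Kraichnan model \cite{CM23,GGM24,Row25}. We use a logarithmic weight, which matches the Batchelor range between $N$ and $K$.

\begin{lemma}\label{lem:mix}
If $s\ge0$ and $\phi_0$ is $\mathcal F_s$-measurable, then
\[
\frac1{T_0}\,\E\int_s^{s+T_0}\|P_>\mathcal S_{s,t}\phi_0\|_p^p\dd t\le CN^{-\epsilon}\,\E\|\phi_0\|_p^p .
\]
\end{lemma}

\begin{proof}
The map $\phi_0\mapsto P_>\mathcal S_{s,\cdot}\phi_0$ is linear and uniformly bounded in $L^\infty$. By Riesz--Thorin interpolation and density, it suffices to prove the estimate for $p=2$ and smooth $\phi_0$.

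Let $\phi=\mathcal S_{s,\cdot}\phi_0$. For a weight $m$ on $\mathbb Z^d$, It\^o's formula shows that the noise contributes $\sum_l\mathcal Jm(l)|\hat\phi(l)|^2$ to the drift of $\sum_lm(l)|\hat\phi(l)|^2$, where
\[
\mathcal Jm(l)=\frac{2d\kappa}{(d-1)|S_N|}\sum_{j\in S_N}|\Pi_jl|^2\big(m(l+j)-m(l)\big).
\]
Consider $m_R(l)=\log(R^2+|l|^2)$ with $R\ge2N$. Put $\varrho=|l|^2/(R^2+|l|^2)$, and let $\vartheta_j$ be the angle between $j$ and $l$. In the Taylor expansion in $j$ the linear term cancels by symmetry, and we get
\[
\mathcal Jm_R(l)=\frac{2d\kappa}{d-1}\,\varrho\,\bigg(\frac1{|S_N|}\sum_{j\in S_N}|j|^2\sin^2\vartheta_j\,(1-2\varrho\cos^2\vartheta_j)+O\Big(\frac{N^3}R\Big)\bigg).
\]
The spherical average of $\sin^2\vartheta\,(1-2\cos^2\vartheta)$ is $(d-1)/(d+2)>0$. The Riemann sums converge uniformly in the direction of $l$, and $\varrho\le1$. Hence there is a constant $L$ such that, for large $N$,
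\[
cN^2\varrho\le\mathcal Jm_R(l)\le CN^2\varrho\qquad\text{whenever }R\ge LN .
\]
We take
\[
m(l)=m_K(l)-m_{LN}(l)=\int_{L^2N^2}^{K^2}\frac{\dd\lambda}{\lambda+|l|^2}.
\]
Then $0\le m\le C\log N$. Since $K^\gamma=N^2$ and $|l|^2/(K^2+|l|^2)\le(|l|/K)^\gamma$,
\[
\mathcal Jm(l)\le-cN^2\big(1-\chi(l/N)\big)^2+C|l|^\gamma .
\]

To estimate the contribution of $b$, let $\psi=(\lambda-\Delta)^{-1}\phi$. Integration by parts gives
\begin{align*}
|\langle b\cdot\nabla\phi,\psi\rangle|&\le|\langle\phi\dv b,\psi\rangle|+|\langle\lambda\psi-\Delta\psi,b\cdot\nabla\psi\rangle|\\
&\le C\|\nabla b\|_\infty\big(\|\phi\|_2\|\psi\|_2+\lambda\|\psi\|_2^2+\|\nabla\psi\|_2^2\big)\le\frac{C\|\phi\|_2^2}{\lambda T_0}.
\end{align*}
After integration in $\lambda$, this is at most $CT_0^{-1}(\log N)\|\phi\|_2^2$. The dissipative term is nonpositive. Integrating in time and using \eqref{linenergy}, we obtain
\[
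N^2\,\E\int_s^{s+T_0}\|P_>\phi\|_2^2\dd t\le C(\log N)\,\E\|\phi_0\|_2^2 .
\]
As $N^2T_0=N^{2\epsilon}$, the lemma follows.
\end{proof}

\noindent\textsl{Step 2: The size of the fluctuations.} We show that
\begin{equation}\label{fluct}
\|v\|_{p,\tau}\le CN^{-1+\epsilon}.
\end{equation}
Fix $s$, and put $f=\bar u(s)$ and $\psi(t)=\mathcal S_{s,t}f-f$. The noise contributes
\[
p(p-1)\kappa\int\psi^{p-2}|\nabla f|^2-p\kappa\int\psi^{p-1}\Delta f
\]
to the drift of $\|\psi\|_p^p$. We use \eqref{ubar}, \eqref{coercive} and the bounds $\|b\|_p\le C$, $\|\nabla b\|_\infty\le T_0^{-1}$. The whole drift is then at most
\[
CT_0^{-1}\|\psi\|_p^p+Ce^{-cs}\big(\|\psi\|_p^{p-1}+\|\psi\|_p^{p-2}\big)\le CT_0^{-1}\big(\|\psi\|_p^p+e^{-cs}T_0^{p/2}\big).
\]
Gr\"onwall's inequality gives $\E\|\psi(t)\|_p^p\le Ce^{-cs}T_0^{p/2}$ for $t\le s+T_0$. Also, $\|P_>f\|_p\le CN^{-1}e^{-cs}$ and $N^{-1}\le T_0^{1/2}$.

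For $s\le t<\tau$ we have $u(t)=\mathcal S_{s,t}v(s)+\psi(t)+f$. Lemma \ref{lem:mix}, applied to $\mathbf 1_{\{s<\tau\}}v(s)$, yields
\[
\frac1{T_0}\,\E\int_s^{s+T_0}\mathbf 1_{\{t<\tau\}}\|P_>u(t)\|_p^p\dd t\le CN^{-\epsilon}\,\E\big[\mathbf 1_{\{s<\tau\}}\|v(s)\|_p^p\big]+Ce^{-cs}T_0^{p/2}.
\]
Integration over $s\ge0$ controls all times $t\ge T_0$. The choice $s=0$, for which $v(0)=0$, controls the remaining times. Hence
\[
\|P_>u\|_{p,\tau}^p\le CN^{-\epsilon}\|v\|_{p,\tau}^p+CT_0^{p/2}.
\]
The norm $\|v\|_{p,\tau}$ is finite by \eqref{energy} and \eqref{ubar}. Inserting the last bound into Lemma \ref{lem:large} and absorbing proves \eqref{fluct} for large $N$.

\medskip
\noindent\textsl{Step 3: Estimates at the dissipation scale.} Define
\[
\mathcal N=K^{2p}\|v\|_p^p+\sum_{i,j}\|\partial_{ij}u\|_p^p,\qquad\mathcal R=K^2\big(\|v\|_p+N^{-1}e^{-ct}\big),
\]
with $c$ as in \eqref{ubar}. We claim that, up to time $\tau$,
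\begin{equation}\label{Nineq}
\dd\mathcal N\le CN^2\mathcal R^p\dd t+\dd\mathcal M
\end{equation}
for a local martingale $\mathcal M$.

For $\|v\|_p^p$, the noise and the term $\kappa\Delta v$ together give the drift
\[
p(p-1)\kappa\int v^{p-2}|\nabla\bar u|^2-2p\kappa\int v^{p-1}\Delta\bar u .
\]
The nonlinear terms $b\cdot\nabla v+\cV v\cdot\nabla\bar u$ contribute at most $CN^2\|v\|_p^p$, and the dissipation is nonpositive. After multiplication by $K^{2p}$, all these terms are at most $CN^2\mathcal R^p$.

Next let $f=\partial_{ij}u$ and $r_k=\partial_{ij}(\xi_k\cdot\nabla u)-\xi_k\cdot\nabla f$. Then
\[
\dd f=\big(\kappa\Delta f-\nu\Lambda^\gamma f-\partial_{ij}(b\cdot\nabla u)\big)\dd t-\sum_k(\xi_k\cdot\nabla f+r_k)\dd W^k .
\]
Because $Q(0)=2\kappa I$ and $\nabla Q(0)=0$, we have
\begin{gather*}
\sum_k|\xi_k\cdot\nabla f|^2=2\kappa|\nabla f|^2,\qquad\sum_kr_k\xi_k=\partial_{ij}Q(0)\nabla u,\\
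\sum_kr_k^2\le CN^2|\nabla^2u|^2+CN^4|\nabla u|^2 .
\end{gather*}
In It\^o's formula for $\|f\|_p^p$, the first sum cancels the contribution of $\kappa\Delta f$. The second gives the term $p\int\nabla(f^{p-1})\cdot\partial_{ij}Q(0)\nabla u$, which is at most $CN^2\|\nabla^2u\|_p^p$ after integration by parts. For the third we use
\[
N\|\nabla u\|_p\le C\big(\|\nabla^2v\|_p+N^2\|v\|_p+Ne^{-ct}\big)\le C\big(\|\nabla^2u\|_p+\mathcal R\big).
\]
The nonlinearity contributes at most $C(\|\nabla b\|_\infty+\|\nabla u\|_\infty)\|\nabla^2u\|_p^p$. Apart from the dissipation, the drift of $\|f\|_p^p$ is therefore bounded by
\begin{equation}\label{growth}
CN^2\big(\|\nabla^2u\|_p^p+\mathcal R^p\big).
\end{equation}

Let $L'\ge1$, and let $\tilde f$ be a standard mollification of $f$ at scale $(L'K)^{-1}$. Then $\|\tilde f\|_p\le C_{L'}\mathcal R$. By \eqref{coercive} and Jensen's inequality,
\[
\int f^{p-1}\Lambda^\gamma f\ge c(L'K)^\gamma\|f-\tilde f\|_p^p\ge c(L')^\gamma N^2\|f\|_p^p-C_{L'}N^2\mathcal R^p .
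\]
Sum over $i,j$ and choose $L'$ large enough to absorb the first term in \eqref{growth}. This proves \eqref{Nineq}.

\medskip
\noindent\textsl{Step 4: The stopping time is infinite.} By \eqref{fluct}, \eqref{Nineq} and localisation, every bounded stopping time $\eta\le\tau$ satisfies
\[
\E\,\mathcal N(\eta)\le CN^2\big(K^2N^{-1+\epsilon}\big)^p .
\]
Stop when $\mathcal N$ first reaches $(K^2N^{-1+2\epsilon})^p$. Outside an event of probability at most $CN^{2-\epsilon p}\le CN^{-q}$, we then have, for all $t\le\tau$,
\[
\|v\|_p\le N^{-1+2\epsilon},\qquad\|\nabla^2v\|_p\le CK^2N^{-1+2\epsilon}.
\]
The same bounds hold for $\cV v$, up to constants. Since $K^{d/p}\le N^\epsilon$, the Gagliardo--Nirenberg inequality and \eqref{ubar} give
\[
\|v\|_\infty\le CN^{-1+3\epsilon},\qquad\|\nabla u\|_\infty+\|\nabla\cV u\|_\infty\le CN^{2/\gamma-1+3\epsilon}.
\]
By \eqref{param}, for large $N$ the first bound is at most $N^{-1+\varepsilon}$ and the second is at most $\frac12T_0^{-1}$. Continuity of the paths now excludes $\tau<\infty$. Hence $\tau=\tm=\infty$ outside the exceptional event, and Theorem \ref{thm:global} is proved. \qed

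\section{Conclusion and outlook}\label{sec:outlook}

For the multidimensional fractional Burgers' equation, smooth isotropic transport noise lowers the order of dissipation needed for large-data regularity, with high probability, from $1$ to $2/3$ and no further. Below $2/3$, high-frequency noise itself generates shocks. The following cases are not covered by our results.
\begin{itemize}
\item The exponent $\gamma=2/3$ is left open. There the parameter $\lambda$ in the proof of Theorem \ref{thm:gain} equals one, and \eqref{param} cannot be satisfied.
\item We have not treated compressible noise, which includes every nontrivial noise in the one-dimensional setting of \cite{ABT19}, or strongly anisotropic noise such as random shears.
\item For SQG we have proved only the positive result. Lemma \ref{lem:twopoint} relies on the locality of the Burgers velocity, and we do not know whether noise creates singularities in SQG when $\gamma<2/3$.
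\end{itemize}

\end{document}
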